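\documentclass{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathsf m}

\begin{document}

\title{Dilution induced order in the frustrated $XY$ antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that deleting a small density $p$ of spins at random from the classical $J_1$--$J_2$ $XY$ antiferromagnet on $\Z^2$, with $0<|J_1|\le J_2$, turns its two sublattices perpendicular to each other and produces long range chiral order. This effect was predicted by Henley in 1989. We obtain it at all temperatures $T\le J_2\,p|\log p|^{-11}$, and we show that the sublattices are instead nearly collinear when $p\ll T/J_2\ll1$. The proof adapts the change of variables and two-scale Peierls argument used by Crawford and Ruszel for random field induced order. The main new difficulty is the unbroken rotation symmetry, which prevents one from reflecting the interior of a contour at small cost. We overcome it by comparing with a model in an auxiliary gauge field.
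\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns order by quenched disorder. We show that a standard frustrated magnet, from which a small fraction of the spins has been removed, has a low temperature phase in which neighbouring spins are perpendicular and reflection symmetry is broken. Without the vacancies the same magnet is collinear at low temperature.

We begin with the model. Let $S_x\in\mathbb S^1$ for $x\in\Z^2$, and let $\eta_x\in\{0,1\}$ be independent with $\mathbb P(\eta_x=0)=p$. A site with $\eta_x=0$ is a \emph{vacancy}; the other sites are \emph{occupied}. The formal Hamiltonian is
\begin{equation}\label{E:ham}
\HH(S)=J_1\sum_{|x-y|=1}\eta_x\eta_y\,S_x\cdot S_y+J_2\sum_{|x-y|=\sqrt2}\eta_x\eta_y\,S_x\cdot S_y ,
\end{equation}
with sums over unordered pairs. We normalize $J_2=1$. Gibbs measures at inverse temperature $\beta$ are defined for fixed $\eta$ by the DLR equations, with the uniform probability measure on $\mathbb S^1$ at each site.

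If $p=0$ and $|J_1|<2$, a ground state consists of a N\'eel state on the even sublattice and another on the odd sublattice. The angle $\phi$ between them is arbitrary. Henley \cite{Hen}, see also \cite{HP}, argued that this degeneracy is lifted in two opposite ways. The four nearest neighbours of a vacancy feel an uncompensated field of strength $|J_1|$. By tilting through a small angle $g$ they gain an energy of order $|J_1 g\sin\phi|$ and pay one of order $g^2$. Thermal spin waves, in contrast, have most entropy when $\sin\phi=0$. For small $J_1$ this heuristic gives an effective potential per site
\begin{equation}\label{E:heur}
J_1^2\,(c_1\beta^{-1}-c_2\,p)\sin^2\phi,\qquad c_1,c_2>0 .
\end{equation}
Temperature should therefore select the \emph{collinear} states $\phi\in\{0,\pi\}$, and dilution the \emph{anticollinear} states $\phi=\pm\pi/2$. The two anticollinear states are exchanged by a reflection of the spins but not by a rotation, so the Mermin--Wagner theorem allows them to coexist.

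The model is the canonical example of order by disorder for continuous spins, a notion which goes back to \cite{Vil}. Selection by vacancies has since been studied perturbatively and numerically for the Heisenberg version of \eqref{E:ham} \cite{WM,Mir} and on other lattices \cite{MZ,LVM}, and it has been observed experimentally \cite{Smi}. The same literature gives reasons not to take \eqref{E:heur} for granted. Adjacent vacancies act on $\cos\phi$ as a random field, and they generate random dipolar textures which are expected to destroy magnetic order even at zero temperature \cite{Mir,DAV}.

On the mathematical side, Biskup, Chayes and Kivelson \cite{BCK} proved the thermal half of Henley's prediction, for $p=0$. They use reflection positivity, which is also the usual route to chiral order in clean frustrated $XY$ models, see \cite{Nus}. Quenched dilution destroys that property. Crawford \cite[Section 1]{Cr} raised the diluted problem as open and asked whether the methods of random field induced order apply to it. He and Ruszel \cite{CR} later extended those methods to the two-dimensional $XY$ ferromagnet in a uniaxial random field. To our knowledge, order in the diluted model has not been proved for any $J_1\ne0$ and $p>0$.

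\subsection{Main Theorem}
Put
\begin{equation}\label{E:scales}
\lambda=|\log p|,\qquad r=\lfloor p^{-1/4}\rfloor,\qquad \ell=\lceil(\lambda/p)^{1/2}\rceil,\qquad n=\lceil\lambda^6\rceil,\qquad L=n\ell .
\end{equation}
A \emph{block} is a square $Q=z+[0,L]^2$ with $z\in L\Z^2$. Our order parameter is the staggered chirality
\[
\chi_x=(-1)^{x_1+x_2}\eta_x\eta_{x+e_1}\det(S_x,S_{x+e_1}),\qquad \chi_Q=L^{-2}\sum_{x\in z+\{0,\dots,L-1\}^2}\chi_x .
\]
It is invariant under rotations of the spins and odd under reflections. In a ground state of the pure model it equals $\sin\phi$.

\begin{theorem}\label{T:main}
Let $0<|J_1|\le J_2=1$. There are $p_0,C>0$, depending only on $J_1$, such that the following holds for $0<p<p_0$ and almost every $\eta$. There is a family $\mathbb D_\eta$ of blocks, of density at most $p^{1/1000}$, such that for every
\[
\beta\ge p^{-1}|\log p|^{11}
\]
the model has two Gibbs measures $\mu^+,\mu^-$ satisfying
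\[
\pm\mu^\pm(\chi_Q)\ge1-C|\log p|^{-1/2}\qquad\text{for all blocks }Q\notin\mathbb D_\eta .
\]
They are invariant under rotations of the spins and are exchanged by reflections.
\end{theorem}

The next result shows that the threshold for $\beta$ is correct up to the logarithm.

\begin{theorem}\label{T:thermal}
Let $0<|J_1|\le J_2=1$. There are a constant $C$ and a function $\epsilon$, depending only on $J_1$, with $\epsilon(\beta)\to0$ as $\beta\to\infty$ and the following property. For all $p$ and $\beta$, almost every $\eta$ and every Gibbs measure $\mu$,
\[
\limsup_{N\to\infty}\frac1{(2N+1)^2}\sum_{\|x\|_\infty\le N}\mu(\chi_x^2)\le C\beta p+\epsilon(\beta).
\]
\end{theorem}

Thus the weakly diluted magnet passes from collinear to anticollinear at a temperature $p^{1+o(1)}$. Our range of couplings is smaller than the full degenerate range $|J_1|<2J_2$, and we make no claim for $J_2<|J_1|<2J_2$. The restriction is needed only in Proposition \ref{P:vac}, a deterministic statement about one vacancy.

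\subsection{A proof sketch}
We take our strategy from \cite{Cr,CR}, who in turn credit \cite{Pres}, although we use none of their estimates. Their key idea is to remove the response of the spins to the disorder by a change of variables $\theta\mapsto\theta-\cos(\theta)g$ adapted to the local spin direction. This exposes a double well potential. Contours are then defined on a scale above the width of a domain wall, and surgery is performed in a thin layer of low energy.

A vacancy is not a weak perturbation, so our corrector $g$ solves a nonlinear problem. We prove that the optimal texture $\bar\sigma$ around one vacancy is unique up to $O(2)$, is stable, and approaches the anticollinear state $\sigma^+$. Near a vacancy $v$ our change of variables is
\[
\sigma\longmapsto\tau=\sigma-O_v(\bar\sigma-\sigma^+),
\]
where $O_v\in O(2)$ is the local frame of $\sigma$. The excess energy of $\sigma$ controls both the Dirichlet energy of $\tau$ and the failure of $\tau$ to be anticollinear at the vacancies. Points have capacity of order $1/\lambda$ on the relevant scales, which suggests that walls have width $\ell$. We define contours on the larger scale $L$.

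At this point the method of \cite{Cr,CR} meets an obstacle. There the spins are close to one of two fixed vectors along the boundary of a contour. Here only the relative angle is pinned, and the common direction of the spins can turn many times along a long contour. No reflection of the interior matches the exterior, and repairing the mismatch by a smooth rotation may cost an energy quadratic in the length of the contour.

We therefore leave the mismatch in place and regard it as a gauge field. Its flux is supported near the contour and is controlled by the energy of the thin layer. We then remove the gauge field from the partition function, not from individual configurations. Moving flux between two points at distance $d$ changes the free energy by $O(\log d)$, whatever $\eta$ is, because the free energy is periodic and semiconcave in the amount of flux moved. This is a relative of Bloch's theorem on persistent currents \cite{Wat} and of the second order estimates used to prove the Mermin--Wagner theorem \cite{Pf}. Per block of the contour we gain an energy of order $\lambda^4$ and pay $O(\lambda^{7/2})$.

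Section \ref{S:not} fixes notation and defines contours. Section \ref{S:surg} carries out the surgery and Section \ref{S:peierls} deduces Theorem \ref{T:main}. The deterministic estimates stated along the way are proved in Section \ref{S:proofs}, as is Theorem \ref{T:thermal}. Section \ref{S:rand} contains the estimate on the disorder.

\section{Notation: Hamiltonians, boxes and contours}\label{S:not}

\subsection{Scales and regions}
Constants $C,c>0$ depend only on $J_1$, and $a\lesssim b$ means $a\le Cb$. Except in Section \ref{S:thermal}, $p$ is assumed small enough in terms of $J_1$.

Regions are closed subsets of $\R^2$, and their \emph{sites} are their points in $\Z^2$. A \emph{plaquette} is a unit square with corners in $\Z^2$. A \emph{box} is a square $z+[0,\ell]^2$ with $z\in\ell\Z^2$, so a block consists of $n^2$ boxes. Every plaquette lies in exactly one box, while adjacent boxes share sites. A family $\Gamma$ of blocks is \emph{connected} if its union is connected, and $|\Gamma|$ is the number of its blocks. We write $Q^+$ for the union of a block $Q$ and its eight neighbours, and $\Lambda=\Lambda_N=[-NL,NL]^2$.

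\subsection{Hamiltonians and Dirichlet energies}
Reversing the spins on the odd sublattice changes the signs of $J_1$ and $\chi$. We may thus assume $\kappa:=J_1/2\in(0,\frac12]$. Identify $\R^2$ with $\mathbb C$ and set $\sigma_x=(-1)^{x_2}S_x$. The formula for $\chi_x$ is unchanged in these variables.

A plaquette $P$ has an even diagonal ($j=0$) and an odd diagonal ($j=1$), according to the parity of $x_1+x_2$ at the endpoints. Let $\nabla_ju$ be the value of $u$ at the upper end of diagonal $j$ minus its value at the lower end, and let $\mm_ju$ be the mean of the two values. The dependence on $P$ is suppressed. Then $\nabla_j(uv)=\mm_ju\,\nabla_jv+\mm_jv\,\nabla_ju$. For any $\R^2$-valued $u$ put
\[
h_P(u)=\tfrac12|\nabla_0(\eta u)|^2+\tfrac12|\nabla_1(\eta u)|^2+\kappa\,\nabla_0(\eta u)\cdot\nabla_1(\eta u),\qquad \HH_R(u)=\sum_{P\subset R}h_P(u).
\]
Expanding shows that $\sum_Ph_P(\sigma)$ is \eqref{E:ham}, up to terms independent of the spins. As a function of $\eta u$, the energy is invariant under $O(2)$, under lattice translations and under the reflections $x_i\mapsto-x_i$. Moreover
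\begin{equation}\label{E:ell}
\tfrac14\sum_j|\nabla_j(\eta u)|^2\le h_P(u)\le\tfrac34\sum_j|\nabla_j(\eta u)|^2 .
\end{equation}
Let $\mu_N$ be the probability measure with density $e^{-\beta\HH_\Lambda}/Z$. Its weak limit points as $N\to\infty$ are $O(2)$-invariant Gibbs measures.

The Dirichlet energy $\EE_R(u)$ is the sum of $|\nabla_ju|^2$ over those diagonals of plaquettes in $R$ whose two ends are occupied. We will use the standard logarithmic bound on effective resistance in the plane: if $R$ is a lattice square of side $m\ge2$ and $x,y\in R$ have parity $j$, then
\begin{equation}\label{E:res}
|u_x-u_y|^2\lesssim\log m\sum_{P\subset R}|\nabla_ju|^2 .
\end{equation}

The anticollinear state $\sigma^+$ equals $1$ on even sites and $i$ on odd sites. The following proposition, proved in Section \ref{S:vac}, says that one vacancy selects it.

\begin{proposition}\label{P:vac}
Let $r\ge4$, suppose that the origin is the only vacancy in $K=[-r,r]^2$, and let $E_r$ be the minimum of $\HH_K$ over spin configurations. There is a spin configuration $\sigma^\circ$, equal to $\sigma^+$ on $\partial K$, with $\HH_K(\sigma^\circ)\le E_r+C/r\lesssim1$ and the following property. For every spin configuration $\sigma$ there is $O\in O(2)$ such that
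\[
\EE_K(\sigma-O\sigma^\circ)+\max_{\|x\|_\infty=1}|\sigma_x-O\sigma^\circ_x|^2\lesssim\HH_K(\sigma)-E_r+1/r .
\]
\end{proposition}

\subsection{Bad behaviour from the vacancies}
The \emph{core} of a vacancy $v$ is $K_v=v+K$, with $r$ as in \eqref{E:scales}. Let $V_R$ be the number of vacancies in $R$.

\begin{definition}
A box $B$ is \emph{clean} if $1\le V_B\le3\lambda$ and the cores of its vacancies are pairwise disjoint and contained in $B$. Otherwise it is \emph{dirty}. Put $W_B=0$ for clean boxes and $W_B=1+V_B/\lambda$ for dirty ones. A finite family $\Gamma$ of blocks is \emph{regular} if the sum of $W_B$ over its boxes is at most $|\Gamma|/2$.
\end{definition}

Let $d$ be the sup-distance between centres of blocks, divided by $L$. We define $\mathbb D_\eta$ to be the set of blocks $Q$ for which some finite connected family $\Gamma$ with $d(Q,\Gamma)\le|\Gamma|$ is not regular. For given $Q$ and $m$, at most $C^m$ connected families satisfy $d(Q,\Gamma)\le|\Gamma|=m$. The next lemma is proved in Section \ref{S:rand}.

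\begin{lemma}\label{L:dirty}
Almost surely $\mathbb D_\eta$ has density at most $p^{1/1000}$.
\end{lemma}

We next define a reference configuration $\bar\sigma$. If $v$ is a vacancy of a clean box, set $\bar\sigma_x=I_v\sigma^\circ_{x-v}$ on $K_v$. Here $I_v$ is the identity for even $v$, and the reflection exchanging $1$ and $i$ for odd $v$. Set $\bar\sigma=\sigma^+$ everywhere else. Then $\bar\sigma=\sigma^+$ on the boundary of each of these cores and on the boundary of every box.

The \emph{excess energy} of a box is
\[
X_B(\sigma)=\begin{cases}\HH_B(\sigma)-V_BE_r&\text{if $B$ is clean},\\ \HH_B(\sigma)&\text{if $B$ is dirty.}\end{cases}
\]
It is nonnegative by \eqref{E:ell}. We also write $\hat X_B=X_B+\lambda/r$. Since $h_P(\sigma^+)=0$ when $P$ has no vacant corner, Proposition \ref{P:vac} gives
\begin{equation}\label{E:ref}
X_B(\bar\sigma)\lesssim\lambda/r\ \text{ and }\ \EE_B(\bar\sigma)\lesssim\lambda\quad(B\text{ clean}),\qquad X_B(\bar\sigma)\lesssim\lambda W_B\quad(B\text{ dirty}).
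\end{equation}

\subsection{Bad behaviour from the spins, and contours}
A box is \emph{calm} for $\sigma$ if it is clean and $X_B(\sigma)\le\lambda^{-3/2}$. The change of variables yields the following lemma, proved in Section \ref{S:cov}.

\begin{lemma}\label{L:cov}
\textup{(a)} If $B$ is calm for $\sigma$, there are $O_B\in O(2)$ and a real function $f^B$ such that $O_B\sigma=e^{if^B}\bar\sigma$ at the occupied sites of $B$, and
\[
\|f^B\|_\infty^2\lesssim\lambda\hat X_B(\sigma)\lesssim\lambda^{-1/2},\qquad \EE_B(f^B)\lesssim\lambda^2\hat X_B(\sigma).
\]
\textup{(b)} If $B$ is clean and $f$ is real with $\|f\|_\infty\le1$, then
\[
X_B(e^{if}\bar\sigma)\lesssim\lambda/r+\EE_B(f)+\lambda\|f\|_\infty^2 .
\]
\end{lemma}

The \emph{sign} of a calm box is $s_B=\det O_B$. Let $x,y\in B$ be nearest neighbours, with $x$ even and neither in the interior of a core. Then
\begin{equation}\label{E:sign}
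\det(\sigma_x,\sigma_y)=s_B\cos(f^B_x-f^B_y)=s_B+O(\lambda^{-1/2}).
\end{equation}
In particular, calm boxes with a common side have the same sign.

\begin{definition}
A block is \emph{good} for $\sigma$ if all its boxes are clean and their excess energies sum to at most $\lambda^4$. Otherwise it is \emph{bad}. A \emph{contour} is a maximal connected family of bad blocks in $\Lambda$.
\end{definition}

\begin{lemma}\label{L:good}
Each good block $Q$ has a sign $s_Q\in\{\pm1\}$ with $|\chi_Q-s_Q|\lesssim\lambda^{-1/2}$. Good blocks with a common side have the same sign.
\end{lemma}

\begin{proof}
At most $\lambda^{11/2}\le\lambda^{-1/2}n$ boxes of $Q$ fail to be calm. So all but a fraction $\lambda^{-1/2}$ of the $n$ rows of boxes are entirely calm, and likewise for columns. Every calm row meets every calm column, so they have a common sign $s_Q$. Cores cover a fraction $O(p^{1/2})$ of a clean box, and \eqref{E:sign} gives the bound on $\chi_Q$. Two good blocks with a common side are crossed by a common calm row or column.
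\end{proof}

\section{Surgery on a contour}\label{S:surg}

In this section $\Gamma$ is a regular contour for $\sigma$, and $U=\Lambda\cap\bigcup_{Q\in\Gamma}Q^+$. The blocks of $U$ which are not in $\Gamma$ are good. All choices below depend on $\sigma$ only through its restriction to $U$.

\subsection{The bulk and the collar}
Fix $Q\in\Gamma$. For each side of $Q$ consider the $n-1$ parallel lines beyond that side, at distances $\ell,2\ell,\dots,(n-1)\ell$. The good blocks of $Q^+\cap\Lambda$ have total excess at most $8\lambda^4$, and a box touches at most two of these lines. We can therefore select a line such that the boxes of these good blocks which touch it have total excess at most $16\lambda^4/(n-1)\lesssim\lambda^{-2}$. The four selected lines bound a closed rectangle $R_Q$ with $Q$ in its interior. Put
\[
D=\Lambda\cap\bigcup_{Q\in\Gamma}R_Q .
\]
This is a connected union of boxes contained in $U$. Let $\partial D$ be its boundary relative to $\Lambda$. The \emph{collar} $\mathfrak C$ is the set of boxes of $\Lambda$ which meet $\partial D$.

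\begin{lemma}\label{L:collar}
Every box of $\mathfrak C$ is calm, and
\[
|\mathfrak C|\lesssim\lambda^6|\Gamma|,\qquad \sum_{B\in\mathfrak C}\hat X_B(\sigma)\lesssim\lambda^{-2}|\Gamma| .
\]
Moreover
\[
\sum_{B\subset D}X_B(\sigma)\ge\tfrac12\lambda^4|\Gamma|,\qquad\sum_{B\subset D}X_B(\bar\sigma)\lesssim\lambda|\Gamma| .
\]
\end{lemma}

\begin{proof}
A box $B\in\mathfrak C$ contains a point of $\partial D\cap\partial R_Q$ for some $Q\in\Gamma$, so $B\subset Q^+$. Blocks of $\Gamma$ do not meet $\partial D$. Hence $B$ lies in a good block of $Q^+$ and touches a line selected for $Q$. This gives $X_B\lesssim\lambda^{-2}$ and the first two bounds.

By regularity, at least half of the blocks of $\Gamma$ contain no dirty box. Being bad, each of them has excess greater than $\lambda^4$. Finally, $D$ has at most $9n^2|\Gamma|$ boxes and its dirty boxes all lie in $\Gamma$. The last bound thus follows from \eqref{E:ref} and regularity.
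\end{proof}

\subsection{Boundary surgery}
We construct a spin configuration $\sigma^B$ on each box $B\subset\Lambda$. These configurations need not agree at sites shared by different boxes.

\smallskip\noindent\textbf{Modification 1: reflecting the components of the complement.}
Let $\Omega$ be a component of $\Lambda\setminus D$. The closed connected sets $\overline\Omega$ and $\Lambda\setminus\Omega$ cover $\Lambda$. A square is unicoherent \cite{Kur}, meaning that any two such sets have connected intersection. So the relative boundary $\partial\Omega\subset\partial D$ is connected.

The boxes containing a given point of $\partial D$ are calm and are linked through common sides, so they have the same sign. This sign is locally constant on $\partial D$, and hence takes a single value $s_\Omega$ on $\partial\Omega$. Choose $O_\Omega\in O(2)$ with determinant $s_\Omega$. For each box whose interior lies in $\Omega$, set
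\[
\sigma^B=O_\Omega\sigma .
\]

\noindent\textbf{Modification 2: interpolating to the reference configuration.}
For $x\in D$ let $\zeta_x=(1-\operatorname{dist}_\infty(x,\partial D)/\ell)_+$, with $\zeta=0$ if $\partial D$ is empty. This function equals $1$ on $\partial D$ and vanishes on boxes outside $\mathfrak C$. For $B\subset D$ set
\[
\sigma^B=\begin{cases}e^{i\zeta f^B}\bar\sigma&\text{if }B\in\mathfrak C,\\ \bar\sigma&\text{otherwise,}\end{cases}
\]
where $f^B$ is given by Lemma \ref{L:cov}(a).

\begin{lemma}\label{L:gain}
We have $\displaystyle\sum_{B\subset\Lambda}\HH_B(\sigma^B)\le\HH_\Lambda(\sigma)-\tfrac13\lambda^4|\Gamma|$.
\end{lemma}

\begin{proof}
Boxes outside $D$ keep their energy. For a collar box in $D$ we have $\EE_B(\zeta f^B)\lesssim\EE_B(f^B)+\|f^B\|_\infty^2$. The two parts of Lemma \ref{L:cov} then give $X_B(\sigma^B)\lesssim\lambda^2\hat X_B(\sigma)$. By Lemma \ref{L:collar},
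\[
\sum_{B\subset D}\big[X_B(\sigma^B)-X_B(\sigma)\big]\le\big(C+C\lambda-\tfrac12\lambda^4\big)|\Gamma| .\qedhere
\]
\end{proof}

\subsection{Gluing with a gauge field}
A \emph{gauge field} assigns an angle $A_{P,x}$ to each plaquette $P\subset\Lambda$ and each corner $x$ of $P$. Define
\[
\HH^A(\sigma)=\sum_{P\subset\Lambda}h_P\big((e^{iA_{P,x}}\sigma_x)_{x\in P}\big),\qquad Z(A)=\int e^{-\beta\HH^A(\sigma)}\,d\sigma ,
\]
so that $Z(0)=Z$. Let $e=xy$ be a nearest neighbour bond shared by two plaquettes $P,P'\subset\Lambda$, labelled so that $x,P,y,P'$ run counterclockwise around the midpoint of $e$. The \emph{flux} at $e$ is
\[
F_e=A_{P,x}-A_{P,y}+A_{P',y}-A_{P',x}\pmod{2\pi},
\]
represented in $(-\pi,\pi]$. The following lemma holds for every $\eta$ and $\beta$. It is proved in Section \ref{S:flux}.

\begin{lemma}\label{L:flux}
Let $U\subset\Lambda$ be a connected union of $m$ blocks. Suppose that $A_{P,x}=0$ for $x\notin U$ and that $F_e=0$ for $e\not\subset U$. Then
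\[
\big|\log Z(A)-\log Z\big|\lesssim\beta\log L\,\Big(m+\sum_e|F_e|\Big).
\]
\end{lemma}

We now assemble the pieces $\sigma^B$. Set $\sigma'=1$ on $D$ and $\sigma'=O_\Omega\sigma$ on each component $\Omega$. For $x\in P\subset B$ define $A$ by
\[
e^{iA_{P,x}}\sigma'_x=\sigma^B_x .
\]
Then $A_{P,x}=0$ for $x\notin D$, the field $A$ depends only on the spins in $U$, and
\begin{equation}\label{E:glue}
\HH^A(\sigma')=\sum_{B\subset\Lambda}\HH_B(\sigma^B).
\end{equation}

\begin{lemma}\label{L:cost}
This gauge field satisfies $Z(A)\le Z\exp(C\beta\lambda^{7/2}|\Gamma|)$.
\end{lemma}

\begin{proof}
Flux can occur only at a bond in the common side of two boxes $B,B'$. There it is, up to sign, the increment of $\arg(\sigma^B/\sigma^{B'})$ along the bond. There are four cases.

If neither box lies in $D$, their interiors lie in the same component, and $\sigma^B=\sigma^{B'}$ on the side.

If $B\subset D$ and the interior of $B'$ lies in $\Omega$, the side is part of $\partial\Omega$. On it $\sigma^B=O_B\sigma$ and $\sigma^{B'}=O_\Omega\sigma$. Since $\det O_B=\det O_\Omega$, the ratio is constant and there is no flux.

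If both boxes lie in $D$ and one of them is outside $\mathfrak C$, both configurations equal $\bar\sigma$ on the side.

If both lie in $D$ and belong to $\mathfrak C$, they have the same sign, so $f^B-f^{B'}$ is constant on the side. The ratio is $e^{i\zeta(f^B-f^{B'})}$, and $\zeta$ has total variation at most $1$ along the side. The absolute values of the fluxes there sum to at most $\|f^B\|_\infty+\|f^{B'}\|_\infty$.

Lemmas \ref{L:cov} and \ref{L:collar} and the Cauchy--Schwarz inequality now give
\[
\sum_e|F_e|\lesssim\sum_{B\in\mathfrak C}(\lambda\hat X_B)^{1/2}\lesssim(\lambda\cdot\lambda^6\cdot\lambda^{-2})^{1/2}|\Gamma|=\lambda^{5/2}|\Gamma| .
\]
Apply Lemma \ref{L:flux}, with $m\le9|\Gamma|$ and $\log L\lesssim\lambda$.
\end{proof}

\section{The Peierls argument}\label{S:peierls}

\begin{lemma}[Peierls estimate]\label{L:peierls}
If $\beta\ge\lambda^{11}/p$ and $\Gamma$ is regular, then for every $N$
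\[
\mu_N(\Gamma\text{ is a contour})\le e^{-\beta\lambda^4|\Gamma|/4}.
\]
\end{lemma}

\begin{proof}
The event depends only on the spins $\sigma_U$ in $U$. Fix a value of $\sigma_U$ for which it occurs. This fixes $D$, $A$, the maps $O_\Omega$ and $\sigma'_U$. Outside $U$ the map $\sigma\mapsto\sigma'$ applies a fixed isometry at each site, so it preserves the reference measure. Lemma \ref{L:gain} and \eqref{E:glue} give
\[
\int e^{-\beta\HH_\Lambda(\sigma)}\,d\sigma_{\Lambda\setminus U}\le e^{-\beta\lambda^4|\Gamma|/3}\int e^{-\beta\HH^A(\sigma')}\,d\sigma'_{\Lambda\setminus U}.
\]
Let $k\lesssim L^2|\Gamma|$ be the number of sites of $U$. Turning each spin in $U$ by at most $1/\beta$ changes $\beta\HH^A$ by at most $Ck$. The last integral is therefore at most $(C\beta)^kZ(A)$. We apply Lemma \ref{L:cost}, whose bound is uniform in $\sigma_U$, integrate over $\sigma_U$ and divide by $Z$. The probability is at most
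\[
\exp\Big(\big[-\tfrac13\beta\lambda^4+C\beta\lambda^{7/2}+CL^2\log\beta\big]|\Gamma|\Big).
\]
Finally $L^2\lesssim\lambda^{13}/p$ and $\beta^{-1}\log\beta\lesssim p\lambda^{-10}$, so $L^2\log\beta\lesssim\beta\lambda^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $\eta$ satisfying Lemma \ref{L:dirty}, and let $Q,Q'\notin\mathbb D_\eta$ be blocks of $\Lambda$. A \emph{chain} is a sequence of blocks of $\Lambda$ in which consecutive blocks share a side. If a chain of good blocks joins $Q$ to $Q'$, then $\chi_Q\chi_{Q'}\ge1-C\lambda^{-1/2}$ by Lemma \ref{L:good}.

Otherwise, by planar duality for site percolation, a single contour $\Gamma$ meets every chain from $Q$ to $Q'$. It satisfies $\min\{d(Q,\Gamma),d(Q',\Gamma)\}\le|\Gamma|$. Indeed, if this failed, the smallest rectangle of blocks containing $\Gamma$ would contain neither $Q$ nor $Q'$ and would not join opposite sides of $\Lambda$, so some chain would avoid it. By the definition of $\mathbb D_\eta$, the contour $\Gamma$ is regular. Lemma \ref{L:peierls} bounds the probability of this alternative by $2\sum_{m\ge1}C^me^{-\beta\lambda^4m/4}\le p$. Every weak limit point $\mu$ of $\mu_N$ therefore satisfies
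\begin{equation}\label{E:lro}
\mu(\chi_Q\chi_{Q'})\ge1-C\lambda^{-1/2}\qquad\text{for all }Q,Q'\notin\mathbb D_\eta .
\end{equation}

Choose blocks $Q_k\notin\mathbb D_\eta$ tending to infinity such that $\chi_{Q_k}$ converges weakly in $L^2(\mu)$, say to $M$. Then $M$ is tail measurable, $|M|\le1$, and $M\circ O=(\det O)M$ almost surely for each $O\in O(2)$. In particular $\mu(M)=0$. A tail measurable density preserves the DLR equations, so $\mu^\pm=(1\pm M)\mu$ are Gibbs measures. They have the stated symmetries. Since $\mu(\chi_Q)=0$, \eqref{E:lro} gives
\[
\pm\mu^\pm(\chi_Q)=\mu(M\chi_Q)\ge1-C\lambda^{-1/2}\qquad\text{for }Q\notin\mathbb D_\eta.\qedhere
\]
\end{proof}

\section{Proofs}\label{S:proofs}

\subsection{A single vacancy: proof of Proposition \ref{P:vac}}\label{S:vac}
The energy $\HH_K$ is a sum of four quadrant energies, which are mirror images of each other. We first study $H=\HH_{K^+}$, where $K^+=[0,r]^2$. Vector valued functions are set to $0$ at the vacant origin. Let $P_0=[0,1]^2$ and denote its occupied corners by
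\[
x^-=(1,0),\qquad x^+=(0,1),\qquad x^\circ=(1,1).
\]

\subsubsection{A symmetric critical point}
For real $g$ let $E(g)=H(e^{ig}\sigma^+)$, and write $\tilde x=(x_2,x_1)$. The reflection $x\mapsto\tilde x$ reverses the sign of the cross term in $h_P$, and so does reversal of the odd spins. Combining both with complex conjugation shows that $E$ is invariant under $g_x\mapsto-g_{\tilde x}$. Call $g$ \emph{antisymmetric} if it is fixed by this map.

For antisymmetric $g$ write $a_j=\nabla_jg$ and $t=g_{x^+}-g_{x^-}$. For $P\neq P_0$ we have $\nabla_j(e^{ig}\sigma^+)=2i^{j+1}\sin(a_j/2)e^{i\mm_jg}$. On $P_0$ the two differences are $1$ and $-2\sin(t/2)$. Hence
\begin{equation}\label{E:Eg}
E(g)=\tfrac12-2\kappa\sin\tfrac t2+\sum_{P,j}(1-\cos a_j)-4\kappa{\sum_P}'\sin\tfrac{a_0}2\,\sin\tfrac{a_1}2\,\sin(\mm_1g-\mm_0g).
\end{equation}
Here and below $\sum'$ omits the \emph{central} plaquettes $[k,k+1]^2$, $k\ge0$, on which $a_0=\mm_0g=\mm_1g=0$. Let $\rho=\rho(P)$ be the sup norm of the centre of $P$, and define
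\[
Y_j^2=\sum_{P\ne P_0}\rho\,a_j^2 .
\]
We claim that every antisymmetric $g$ satisfies
\begin{equation}\label{E:hardy}
|g_x|\le Y_j/\sqrt2\quad\text{for $x$ of parity $j$},\qquad\qquad\sum_P\rho^{-1}(\mm_jg)^2\le(2/\pi)^2Y_j^2 .
\end{equation}
Fix $k\ge1$ and consider the shell of plaquettes with $\rho=k+\frac12$. Its odd diagonals form a path with $2k+1$ edges. Its even diagonals form a path with $2k$ edges, together with one edge on which $g$ vanishes. The map $x\mapsto\tilde x$ reverses both paths. For $x$ on the path of parity $j$ we get
\[
4g_x^2=(g_x-g_{\tilde x})^2\le2\rho\sum_{\rm shell}a_j^2\le2Y_j^2 .
\]
Every site with $x_1\ne x_2$ lies on such a path, which proves the first bound. The piecewise linear interpolation $G$ of $g$ along the path has mean zero. Jensen's inequality and Wirtinger's inequality on an interval of length at most $2\rho$ give
\[
\sum_{\rm shell}(\mm_jg)^2\le\int G^2\le(2\rho/\pi)^2\sum_{\rm shell}a_j^2 ,
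\]
which proves the second.

\begin{lemma}\label{L:crit}
The function $E$ has an antisymmetric critical point $g$ with
\[
Y_0\le0.12,\qquad Y_1\le0.34,\qquad\kappa/4\le t\le1/2 .
\]
\end{lemma}

\begin{proof}
Put $\omega_0=1/10$ and $\omega_1=1/4$. Let $g$ minimize $E$ among antisymmetric functions with $|g|\le\omega_j$ on the sites of parity $j$. We will show that these constraints are not active.

Let $w_x=\|x\|_\infty$ and $\varphi=wg$. Let $\partial_jE$ be the derivative of $E$ at $g$ in the direction of the restriction of $\varphi$ to parity $j$. Moving slightly in the opposite direction shrinks $|g|$ and is admissible, so
\begin{equation}\label{E:vi}
\partial_jE\le0,\qquad j=0,1.
\end{equation}
On a central plaquette $\nabla_0\varphi=0$ and $\nabla_1\varphi=(\rho+\frac12)a_1$. On every other plaquette
\begin{equation}\label{E:phi}
\nabla_j\varphi=\rho\,a_j+\mm_jg\,\nabla_jw,\qquad|\nabla_jw|=1,\qquad|\mm_j\varphi|\le\rho\,\omega_j .
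\end{equation}

We first treat the terms $1-\cos a_j$. Let $d^+_x$ and $d^-_x$ count the diagonal neighbours of $x$ in $K^+$ at which $w$ is larger, respectively smaller, than at $x$. Then
\[
{\sum_P}'a_j\,\mm_jg\,\nabla_jw=\tfrac12{\sum_P}'\nabla_j(g^2)\nabla_jw=\tfrac12\sum_{x\text{ of parity }j}(d_x^--d_x^+)g_x^2 .
\]
If $|x_1-x_2|\ge2$ then $d^-_x\ge d^+_x$, and if $x_1=x_2$ then $g_x=0$. The remaining sites are the ends of the odd diagonals of central plaquettes. There $d_x^-\ge d_x^+-1$ and $g_x=\pm a_1/2$. So the displayed sum is nonnegative for $j=0$, and at least $-\frac14\sum_{\rm central}a_1^2$ for $j=1$.

Since $|a_j|\le2\omega_j$, we have $|a_0-\sin a_0|\le|a_0|/150$ and $|a_1-\sin a_1|\le|a_1|/24$. Also $\sum_P|a_j||\mm_jg|\le0.64\,Y_j^2$ by \eqref{E:hardy}. Therefore
\begin{align*}
\sum_P\sin a_0\,\nabla_0\varphi&\ge\Big(1-\frac{1.64}{150}\Big)Y_0^2\ge0.98\,Y_0^2,\\
\sum_P\sin a_1\,\nabla_1\varphi&\ge\frac{23}{24}{\sum_P}'\rho\,a_1^2+\sum_{\rm central}\Big[\frac{23}{24}\Big(\rho+\frac12\Big)-\frac14\Big]a_1^2-\frac{0.64}{24}Y_1^2\ge0.93\,Y_1^2+0.7\,t^2 .
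\end{align*}

Next, $|\mm_1g-\mm_0g|\le0.35$. By \eqref{E:hardy} and \eqref{E:phi}, the contribution of the last sum in \eqref{E:Eg} to $\partial_jE$ is bounded in absolute value by
\[
\kappa{\sum_P}'|a_{1-j}|\big(0.35\,|\nabla_j\varphi|+|a_j|\,|\mm_j\varphi|\big)\le\tfrac12(0.35\cdot1.64+\omega_j)\,Y_0Y_1 .
\]
The term $-2\kappa\sin(t/2)$ contributes only to $\partial_1E$, and by at least $-|t|/2$. Thus \eqref{E:vi} yields
\[
0.98\,Y_0^2\le0.34\,Y_0Y_1,\qquad0.93\,Y_1^2\le\tfrac12|t|-0.7\,t^2+0.42\,Y_0Y_1\le0.09+0.42\,Y_0Y_1 .
\]
The first inequality gives $Y_0\le0.35\,Y_1$. The second then gives $0.783\,Y_1^2\le0.09$. Hence $Y_1\le0.34$ and $Y_0\le0.12$.

By \eqref{E:hardy}, $|g|\le0.085<\omega_0$ on even sites and $|g|\le0.241<\omega_1$ on odd sites. The gradient of $E$ at $g$ is therefore orthogonal to all antisymmetric functions. By the invariance of $E$ it is itself antisymmetric, so it vanishes.

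Finally, compare $g$ with the function equal to $\pm\kappa/4$ at $x^\pm$ and to $0$ elsewhere. Using $h_P\ge0$,
\[
-2\kappa\sin\tfrac t2\le E(g)-\tfrac12\le\tfrac3{16}\kappa^2-2\kappa\sin\tfrac\kappa4\le-\tfrac14\kappa^2 .
\]
This gives $t\ge\kappa/4$.
\end{proof}

\subsubsection{Global minimality and stability}
Let $\sigma^*=e^{ig}\sigma^+$ with $g$ from Lemma \ref{L:crit}. We show that its Lagrange multipliers certify that it is a global minimizer. This is in the spirit of the generalized Luttinger--Tisza method \cite{LK}.

\begin{lemma}\label{L:stab}
For every spin configuration $\sigma$ on $K^+$ we have $\Delta:=H(\sigma)-H(\sigma^*)\ge0$, and there is $O\in O(2)$ with
\[
\EE_{K^+}(\sigma-O\sigma^*)+\max_{x\in\{x^\pm,x^\circ\}}|\sigma_x-O\sigma^*_x|^2\lesssim\Delta .
\]
\end{lemma}

\begin{proof}
Consider the symmetric bilinear form
\[
\mathfrak q(u,v)=\sum_{P,j}(\nabla_ju+\kappa\nabla_{1-j}u)\cdot\nabla_jv ,
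\]
so that $\mathfrak q(u,u)=2H(u)$. Criticality provides numbers $\nu_x$ with $\mathfrak q(\sigma^*,v)=\sum_{x\ne0}\nu_x\,\sigma^*_x\cdot v_x$ for all $v$. Thus $\sigma^*$ lies in the kernel of
\[
\mathfrak r(u,v)=\mathfrak q(u,v)-\sum_{x\ne0}\nu_x\,u_x\cdot v_x .
\]
The form $\mathfrak r$ acts separately and identically on the two components. So its kernel contains $T\sigma^*$ for every real $2\times2$ matrix $T$.

We have $\sigma^*_{x^\circ}=1$ and $\sigma^*_{x^+}+\sigma^*_{x^-}=2i\cos(t/2)$. There is thus a matrix $T$, of norm at most $2$, for which $u=\sigma-T\sigma^*$ satisfies
\[
u_{x^\circ}=0,\qquad u_{x^+}+u_{x^-}=0 .
\]
Since $\sigma$ and $\sigma^*$ are unit vectors, $\sum\nu_x=2H(\sigma^*)$ and
\begin{equation}\label{E:cert}
2\Delta=\mathfrak r(\sigma,\sigma)=\mathfrak r(u,u)=\mathfrak q(u,u)-\mathfrak q(\sigma^*,|u|^2\sigma^*).
\end{equation}
Let $\EE^j=\sum_P|\nabla_ju|^2$. Then $\EE^0+\EE^1=\EE_{K^+}(u)$, and $\mathfrak q(u,u)\ge\frac12\EE_{K^+}(u)$ by \eqref{E:ell}.

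To bound the last term of \eqref{E:cert}, let $P$ have $\rho=k+\frac12$ with $k\ge1$. Its even corners are joined to $x^\circ$ by at most $k$ diagonals. Its odd corners are joined to $\{x^+,x^-\}$ by at most $k$ diagonals, none of them in $P_0$. Also $|u_{x^\pm}|$ is half the value of $|\nabla_1u|$ on $P_0$. By Cauchy--Schwarz,
\[
|u_x|^2\le(k+\tfrac14)\,\EE^j\le\rho\,\EE^j\qquad\text{at each corner $x$ of $P$ of parity $j$.}
\]
On this plaquette
\[
\nabla_j(|u|^2\sigma^*)=\mm_j(|u|^2)\,\nabla_j\sigma^*+2(\mm_ju\cdot\nabla_ju)\,\mm_j\sigma^*,
\]
while $\nabla_j\sigma^*\cdot\mm_j\sigma^*=0$ and $|\nabla_j\sigma^*|\le|a_j|$. The term $(P,j)$ of $\mathfrak q(\sigma^*,|u|^2\sigma^*)$ is therefore at most
\[
\rho\,\EE^j\big(a_j^2+\kappa|a_0a_1|\big)+2\kappa\,|a_{1-j}|\,(\rho\,\EE^j)^{1/2}\,|\nabla_ju| .
\]
The plaquette $P_0$ contributes $|u_{x^+}|^2(b^2-\kappa b)$, where $b=2\sin(t/2)\in(0,\frac12]$. This is at most $\EE^1/16$. Summing, and using Lemma \ref{L:crit} and $\kappa\le\frac12$,
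\[
\mathfrak q(\sigma^*,|u|^2\sigma^*)\le\sum_j\big(Y_j^2+\tfrac12Y_0Y_1+Y_{1-j}\big)\EE^j+\tfrac1{16}\EE^1\le0.38\,\EE^0+0.32\,\EE^1 .
\]
With \eqref{E:cert} this proves $\Delta\ge\frac1{20}\EE_{K^+}(u)$.

It remains to replace $T$ by an isometry. At $x\in\{x^\pm,x^\circ\}$ we have $|u_x|\lesssim\sqrt\Delta$, so
\[
|\sigma^*_x\cdot(T^{\mathsf t}T-I)\sigma^*_x|=\big||T\sigma_x^*|^2-1\big|\lesssim\sqrt\Delta .
\]
These three vectors $\sigma_x^*$ span lines at mutual angles at least $\kappa/4$. A quadratic form on $\R^2$ is determined by its values on three distinct lines, so $\|T^{\mathsf t}T-I\|\lesssim\sqrt\Delta$. Polar decomposition gives $O\in O(2)$ with $\|T-O\|\lesssim\sqrt\Delta$. The lemma follows because $\EE_{K^+}(\sigma^*)\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:vac}]
Extend $g$ and $\sigma^*$ to $K$, evenly in both coordinates. Lemma \ref{L:stab}, applied in each quadrant, shows that $E_r=\HH_K(\sigma^*)\le\HH_K(\sigma^+)=2$.

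Given $\sigma$, let $\Delta=\HH_K(\sigma)-E_r$. The lemma provides one isometry for each quadrant. The two right quadrants share the sites $(1,0)$ and $(2,0)$. At these sites both isometries map $\sigma^*$ to within $C\sqrt\Delta$ of $\sigma$, and the two values of $\sigma^*$ make an angle within $0.35$ of $\pi/2$. So the two isometries differ by $O(\sqrt\Delta)$, and the same holds for the other adjacent pairs. This proves the stability estimate with $\sigma^*$ in place of $\sigma^\circ$.

Now let $\vartheta_x=\min\{1,2-2\|x\|_\infty/r\}$ and $\sigma^\circ=e^{i\vartheta g}\sigma^+$. This configuration equals $\sigma^+$ on $\partial K$, and differs from $\sigma^*$ only on plaquettes with $\rho\ge r/4$. There $|\nabla_j(\vartheta g)|\le|a_j|+2|\mm_jg|/r$. By \eqref{E:hardy} and Lemma \ref{L:crit},
\[
\sum_{P:\,\rho\ge r/4}\big(a_j^2+r^{-2}(\mm_jg)^2\big)\lesssim1/r .
\]
Hence $\HH_K(\sigma^\circ)\le E_r+C/r$ and $\EE_K(\sigma^\circ-\sigma^*)\lesssim1/r$. Since $\sigma^\circ_x=\sigma^*_x$ for $\|x\|_\infty=1$, the proof is complete.
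\end{proof}

\subsection{The change of variables: proof of Lemma \ref{L:cov}}\label{S:cov}
\begin{proof}[Proof of \textup{(a)}]
Write $\hat X=\hat X_B(\sigma)$. For each vacancy $v\in B$ let $\Delta_v=\HH_{K_v}(\sigma)-E_r+1/r$. Proposition \ref{P:vac} gives $O_v\in O(2)$ with
\[
\EE_{K_v}(\sigma-O_v\bar\sigma)+\max_{\|x-v\|_\infty=1}|\sigma_x-O_v\bar\sigma_x|^2\lesssim\Delta_v .
\]
Define a new field $\tau$ on $B$ by
\[
\tau=\sigma-O_v(\bar\sigma-\sigma^+)\ \text{ on }K_v\setminus\{v\},\qquad\tau_v=O_v\sigma^+_v,\qquad\tau=\sigma\ \text{ outside the cores.}
\]
Note that $\tau=\sigma$ on $\partial K_v$. On $K_v\setminus\{v\}$ we have $\tau-O_v\sigma^+=\sigma-O_v\bar\sigma$, and $\nabla_j\sigma^+=0$ everywhere. Using \eqref{E:ell} outside the cores, we obtain
\[
\sum_{P\subset B}\sum_j|\nabla_j\tau|^2+\sum_v\max_{\|x-v\|_\infty\le1}|\tau_x-O_v\sigma^+_x|^2\lesssim\hat X .
\]
The first sum includes the diagonals which end at vacancies.

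Put $\delta=(\lambda\hat X)^{1/2}$. By \eqref{E:res}, $\tau$ oscillates by $O(\delta)$ on each sublattice of $B$. Thus $|\tau-O_v\sigma^+|\lesssim\delta$ throughout $B$, for every $v$. The values of $\sigma^+$ form an orthonormal basis, so any two of the $O_v$ differ by $O(\delta)$. Since $B$ is clean it has a vacancy; let $O_*$ be one of the $O_v$. At occupied sites
\[
y:=\sigma-O_*\bar\sigma=(\tau-O_*\sigma^+)+\sum_v\mathbf 1_{K_v}(O_v-O_*)(\bar\sigma-\sigma^+).
\]
By \eqref{E:ref}, $\|y\|_\infty\lesssim\delta$ and $\EE_B(y)\lesssim\hat X+\lambda\delta^2\lesssim\lambda^2\hat X$.

As $B$ is calm, $\delta\lesssim\lambda^{-1/4}$. Set $O_B=O_*^{-1}$ and define $f^B$ at occupied sites as the principal argument of $O_B\sigma/\bar\sigma=1+O_By/\bar\sigma$. Put $f^B=0$ at vacancies. Then $\|f^B\|_\infty\lesssim\delta$ and
\[
\EE_B(f^B)\lesssim\EE_B(y)+\delta^2\EE_B(\bar\sigma)\lesssim\lambda^2\hat X.\qedhere
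\]
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
For real $\varphi$ let $q(\varphi)=\EE_B(\varphi)+\lambda\|\varphi\|_\infty^2$. By \eqref{E:ell}, \eqref{E:ref} and $V_B\le3\lambda$, we have $\HH_B(\varphi\bar\sigma)\lesssim q(\varphi)$. Hence
\[
\HH_B(\bar\sigma)\lesssim\lambda,\qquad\HH_B(\bar\sigma\sin f)\lesssim q(f),\qquad\HH_B\big(\bar\sigma(1-\cos f)\big)\lesssim\|f\|_\infty^2\,q(f).
\]
Since $\HH_B$ is a nonnegative quadratic form and $\lambda\|f\|_\infty^2\le q(f)$, Cauchy--Schwarz gives $\HH_B(\bar\sigma\cos f)\le\HH_B(\bar\sigma)+Cq(f)$. By the parallelogram law and rotation invariance,
\[
\HH_B(e^{if}\bar\sigma)+\HH_B(e^{-if}\bar\sigma)=2\HH_B(\bar\sigma\cos f)+2\HH_B(\bar\sigma\sin f)\le2\HH_B(\bar\sigma)+Cq(f).
\]
Subtract $2V_BE_r$, and use $X_B(e^{-if}\bar\sigma)\ge0$ and \eqref{E:ref}.
\end{proof}

\subsection{Moving flux: proof of Lemma \ref{L:flux}}\label{S:flux}
Join every site of $\Lambda$ by a segment to the centre of each plaquette of $\Lambda$ containing it. This gives a connected planar graph. Its bounded faces correspond to the bonds shared by two plaquettes. We regard $A_{P,x}$ as a $1$-form on the edge from $x$ to $P$, so that $F_e$ is its circulation around the face $e$.

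If two gauge fields have the same fluxes, their difference has the form $\alpha_P-\alpha_x$ modulo $2\pi$. The term $\alpha_P$ does not affect $h_P$, and the term $\alpha_x$ is removed by rotating the integration variable $\sigma_x$. So $Z(A)$ depends only on the fluxes.

For a bond $e\subset\Lambda$ with midpoint $z$, let $a^e_{P,x}$ be $(2\pi)^{-1}$ times the increment of $\arg(\cdot-z)$ along the edge from $x$ to $P$. This form has circulation $1$ around the face $e$ and $0$ around all other bounded faces. If $e\subset\partial\Lambda$, all these circulations vanish. Let $e,e'$ be bonds at distance at most $3L$, and put $a=a^{e'}-a^e$. At distance $s$ from $e\cup e'$ we have $|a|\lesssim(1+s)^{-1}$, and $|a|\lesssim Ls^{-2}$ when $s\ge10L$. Hence $\sum a_{P,x}^2\lesssim\log L$.

For an arbitrary gauge field $A$ consider $\Phi(q)=\log Z(A+qa)$, $q\in\R$. This function is $2\pi$-periodic, because $2\pi a$ has no flux modulo $2\pi$. With $\langle\cdot\rangle$ denoting the Gibbs average for $\HH^{A+qa}$,
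\[
\Phi''(q)=\beta^2\operatorname{Var}\big(\partial_q\HH^{A+qa}\big)-\beta\big\langle\partial_q^2\HH^{A+qa}\big\rangle\ge-C\beta\sum a_{P,x}^2\ge-C\beta\log L .
\]
By periodicity $\Phi'$ has a zero within distance $2\pi$ on either side of any point. It follows that $|\Phi'|\lesssim\beta\log L$. In words, moving an amount $q$ of flux from $e$ to $e'$ changes $\log Z(A)$ by at most $C\beta|q|\log L$, whatever the other fluxes are. Flux moved to a bond of $\partial\Lambda$ disappears.

Choose a reference bond near the centre of each block of $U$. First move each flux $F_e$ to the reference bond of a block of $U$ containing $e$. This costs at most $C\beta\log L\sum_e|F_e|$. Next choose a spanning tree of the blocks of $U$, two blocks being adjacent when they intersect. Move the accumulated fluxes from the leaves to the root, reducing modulo $2\pi$ before each move. Each of these $m-1$ moves costs at most $C\beta\log L$.

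The flux left at the root is $\sum_eF_e$, which is the circulation of $A$ around the outer face. It involves only the values $A_{P,x}$ with $x\in\partial\Lambda$, so it vanishes if $U\cap\partial\Lambda=\varnothing$. Otherwise we take the root to touch $\partial\Lambda$ and remove this flux by one more move. No flux remains, so the resulting partition function is $Z$. \qed

\subsection{Thermal selection: proof of Theorem \ref{T:thermal}}\label{S:thermal}
The mechanism here is the spin wave selection of \cite{Hen,BCK}. We give a direct argument because we need an exponential moment bound which is uniform in large $\beta$.

In this subsection $\Lambda=[-N,N]^2$, and $|\Lambda|$ is its number of sites. Let $\Sigma$ be the sum of $\det(\sigma_x,\sigma_y)^2$ over the horizontal bonds of $\Lambda$, and let $\theta=\kappa^2/32$. Let $\HH^0$ be the Hamiltonian with $\eta\equiv1$ and $\langle\cdot\rangle^0$ the Gibbs average for $\HH^0_\Lambda$. The vacancies and the boundary condition change the energy by $O(V_\Lambda+N)$. By Jensen's inequality and the DLR equations,
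\[
\theta\,\mu(\Sigma)\le\log\mu(e^{\theta\Sigma})\le C\beta(V_\Lambda+N)+\log\langle e^{\theta\Sigma}\rangle^0 .
\]
Almost surely $V_\Lambda/|\Lambda|\to p$. It therefore suffices to show, for every large integer $m$, that
\begin{equation}\label{E:ld}
\limsup_{\beta\to\infty}\ \limsup_{N\to\infty}\ |\Lambda|^{-1}\log\langle e^{\theta\Sigma}\rangle^0\lesssim\frac{\log m}m .
\end{equation}

Partition the sites into disjoint $m\times m$ \emph{cells}. The $O(mN)$ sites near $\partial\Lambda$ do not affect the limit in $N$. In each cell mark the two lowest sites of the left column. Let $z(\phi,\theta)$ be the integral of $\exp(-\beta\HH^0_{\rm cell}+\theta\Sigma_{\rm cell})$ over the unmarked spins, when the marked spins have relative angle $\phi$.

Given the marked spins, $\HH^0_{\rm cell}$ has a unique zero, which is constant on each sublattice. There $\Sigma_{\rm cell}=m(m-1)\sin^2\phi$, and the Hessian in the angles of the unmarked spins is
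\[
\mathfrak h_\phi(f)=\sum_P\big[(\nabla_0f)^2+(\nabla_1f)^2+2\kappa\cos\phi\,\nabla_0f\,\nabla_1f\big],
\quad\text{with matrix}\quad
\begin{pmatrix}D_0&\kappa\cos\phi\,G\\ \kappa\cos\phi\,G^{\mathsf t}&D_1\end{pmatrix}.
\]
Here $0<D_j\le8$, and $G$ has an entry $\pm2$ for each bond in the interior of the cell. The matrix $\Pi=D_0^{-1/2}GD_1^{-1}G^{\mathsf t}D_0^{-1/2}$ satisfies $0\le\Pi\le1$ by Cauchy--Schwarz. Also $\operatorname{tr}\Pi\ge\operatorname{tr}(GG^{\mathsf t})/64\ge m^2/16$ for large $m$. Thus
\[
\log\frac{\det\mathfrak h_\phi}{\det\mathfrak h_0}=\log\frac{\det(1-\kappa^2\cos^2\phi\,\Pi)}{\det(1-\kappa^2\Pi)}\ge\kappa^2\sin^2\phi\operatorname{tr}\Pi\ge2\theta m^2\sin^2\phi .
\]
Laplace's method applies for fixed $m$, uniformly in $\phi$. For $\beta$ large in terms of $m$ it gives
\[
\sup_\phi z(\phi,\theta)\le2z_0,\qquad z_0:=\inf_{|\phi|\le2\beta^{-1/2}}z(\phi,0).
\]

To bound the numerator of $\langle e^{\theta\Sigma}\rangle^0$, drop the nonnegative terms $h_P$ between cells, except for the plaquette joining the marked sites of each cell to its left neighbour. Integrate the cells of each row from right to left. By \eqref{E:ell}, each pair of marked spins contributes at most $C/\beta$. So the numerator is at most $Ce^{\theta m}\beta^{-1}z_0$ per cell.

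To bound the denominator, restrict all marked spins to angles in $[-\beta^{-1/2},\beta^{-1/2}]$. Without the plaquettes between cells, the integral is at least $c\beta^{-1}z_0$ per cell. Under the corresponding product probability measure, Laplace's method and \eqref{E:res} show that $\beta|\sigma_x-1|^2$ has mean $O(\log m)$ for large $\beta$. There are $O(m)$ omitted plaquettes per cell. By Jensen's inequality, restoring them costs at most a factor $e^{Cm\log m}$ per cell. Comparing the two bounds proves \eqref{E:ld}. \qed

\section{Estimates on the randomness}\label{S:rand}

\begin{proof}[Proof of Lemma \ref{L:dirty}]
The variable $V_B$ is binomial with mean $p(\ell+1)^2\in[\lambda,1.1\lambda]$. Hence
\[
\mathbb P(V_B=0)\le p,\qquad\E e^{sV_B}\le e^{2s\lambda}\quad(0\le s\le1),\qquad\mathbb P(V_B>3\lambda)\le p .
\]
The probability that some vacancy of $B$ lies within distance $r$ of $\partial B$ is $O(pr\ell)=O(p^{1/4}\lambda^{1/2})$. The probability that two of the cores meet is $O(p^2\ell^2r^2)=O(p^{1/2}\lambda)$. So $B$ is dirty with probability at most $p^{1/5}$. By Cauchy--Schwarz,
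\[
\E e^{\lambda W_B/100}\le1+p^{1/10}\big(\E e^{(\lambda+V_B)/50}\big)^{1/2}\le1+p^{7/100}.
\]
The boxes split into four classes of pairwise disjoint boxes, and within each class the $W_B$ are independent. For a family $\Gamma$ of $m$ blocks, H\"older's inequality gives
\[
\E\exp\Big(\frac\lambda{400}\sum_{B\text{ in }\Gamma}W_B\Big)\le(1+p^{7/100})^{n^2m/4}\le2^m .
\]
By Markov's inequality, $\Gamma$ fails to be regular with probability at most $(2p^{1/800})^m$. Therefore
\[
\mathbb P(Q\in\mathbb D_\eta)\le\sum_{m\ge1}(Cp^{1/800})^m\le p^{1/1000}.
\]
The family $\mathbb D_\eta$ is covariant under translations by $L\Z^2$. By the ergodic theorem its density exists and equals this probability almost surely.
\end{proof}

\end{document}
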